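\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[A symmetrization principle on the Heisenberg group]{A symmetrization principle for sharp Sobolev and related inequalities on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 46E35; 35R03; 35B06.}
\keywords{Sobolev inequality; Heisenberg group; best constant; cylindrical symmetry; second variation}

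\begin{abstract}
We prove a substitute for symmetric rearrangement on the Heisenberg group $\Hn$. For $n\geq5$ and $1\leq p\leq(n+1)/3$, each inequality in a large class of $L^p$ Sobolev type inequalities holds for all functions as soon as it holds for the cylindrically symmetric ones. In this range, the sharp constants in the Folland--Stein, Gagliardo--Nirenberg, Nash and Faber--Krahn inequalities are therefore those of problems in two variables. We also show that for $n\geq5$ every ground state of the subcritical nonlinear Schr\"odinger equation on $\Hn$ is cylindrically symmetric. The proof is a second variation argument that needs neither conformal invariance nor an explicit extremal function.
\end{abstract}

\maketitle

\section{Introduction}

On $\R^n$, the search for a sharp Sobolev constant usually starts with the P\'olya--Szeg\H{o} inequality, which reduces the problem to radial functions. Aubin \cite{au} and Talenti \cite{ta} found the best constant for every $p$ in this way. The same reduction applies to the Gagliardo--Nirenberg, Nash and Faber--Krahn inequalities, whether or not their extremals can be written down.

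No such tool has been available on the Heisenberg group. We write $\Hn=\C^n\times\R$, with the law
\begin{align*}
(z,w)\circ(z',w')=\Big(z+z',\,w+w'+\tfrac12\langle iz,z'\rangle\Big),\qquad
\langle z,z'\rangle=\operatorname{Re}\sum_j\bar z_jz_j'.
\end{align*}
The horizontal gradient is $\nabla_Hu=\nabla_zu+\frac12(\partial_wu)\,iz$, and the homogeneous dimension is $Q=2n+2$. For $1\leq p<Q$ and $p^*=\frac{pQ}{Q-p}$, let $S_{n,p}>0$ be the best constant in the Folland--Stein inequality
\begin{align}\label{1.1}
\int_{\Hn}|\nabla_Hu|^p\md\xi\geq S_{n,p}\left(\int_{\Hn}|u|^{p^*}\md\xi\right)^{p/p^*}.
\end{align}

Jerison and Lee \cite{jl} determined $S_{n,2}$. Frank and Lieb \cite{fl} obtained the whole family of conformally invariant inequalities that contains this case, by testing the second variation at a centered optimizer. Their argument was shortened by Hang and Wang \cite{hw}. It was carried to all H-type groups by Q.~Yang \cite{qy} for the sublaplacian, and by Wang and Yang \cite{wy} for its conformal powers of order $0<s<1$. The extremals for the sublaplacian on these groups were classified by Z.~Yang \cite{zy}. For $p=1$, inequality \eqref{1.1} is Pansu's isoperimetric problem, whose solution is given in recent preprints of Chen, Kao and Lien \cite{ckl1,ckl2}.

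All of these proofs start from an explicit candidate for the extremal. For $p\neq1,2$ there is no such candidate. Extremals exist \cite{va} and their rate of decay is known \cite{lo}, but to our knowledge it was not known for any such $p$ that one of them is symmetric. The same difficulty arises for $p=2$ and subcritical exponents, where the method of moving planes takes cylindrical symmetry as a hypothesis \cite{bp}.

In this paper we show that the second variation can replace rearrangement even when the extremal is unknown. Call a function on $\Hn$ \emph{cylindrical} if it depends only on $|z|$ and $w$. Let $\Lip_c^+$ denote the nonnegative, compactly supported functions on $\Hn$ that are Lipschitz in the Euclidean sense. Our main result is the following.

\begin{theorem}\label{th1.1}
Let $n\geq5$ and $1\leq p\leq\frac{n+1}{3}$. Let $A,B,\Psi:[0,\infty)\to[0,\infty)$ be nondecreasing functions that vanish at $0$. Assume that $B$ is continuous and that $\Psi(t)/t$ is nonincreasing. If
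\begin{align}\label{1.2}
\int_{\Hn}|\nabla_Hu|^p\md\xi+\int_{\Hn}A(u)\md\xi\geq\Psi\left(\int_{\Hn}B(u)\md\xi\right)
\end{align}
holds for all cylindrical $u\in\Lip_c^+$, then it holds for all $u\in\Lip_c^+$.
\end{theorem}

In particular, the sharp constant in \eqref{1.1} is that of a weighted inequality on a half-plane.

\begin{corollary}\label{co1.1}
Let $n\geq5$ and $1\leq p\leq\frac{n+1}{3}$. Then
\begin{align}\label{1.3}
S_{n,p}=\left(\frac{(4\pi)^n}{\Gamma(n)}\right)^{p/Q}\inf_U
\frac{\int_0^\infty\!\int_\R\varrho^{\,n-1+p/2}\,|\nabla U|^p\md w\md\varrho}
{\left(\int_0^\infty\!\int_\R\varrho^{\,n-1}\,U^{p^*}\md w\md\varrho\right)^{p/p^*}},
\end{align}
where $U=U(\varrho,w)$ ranges over the nonzero functions with $U(|z|^2/4,w)\in\Lip_c^+$. If $p>1$, then \eqref{1.1} has a cylindrical extremal function.
\end{corollary}

For $p=1$ and $p=2$ the cylindrical problems were solved by Monti \cite{mo} and by Garofalo and Vassilev \cite{gv}. In these two cases \eqref{1.3} gives another route to known constants. The next corollary treats the subcritical inequalities. We read $\int|u|^0$ as the measure of $\{u\neq0\}$.

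\begin{corollary}\label{co1.2}
Let $n\geq5$, $1\leq p\leq\frac{n+1}{3}$ and $0\leq l<q<p^*$. Put $\alpha_1=\frac{p^*(q-l)}{p(p^*-l)}$ and $\alpha_2=\frac{p^*-q}{p^*-l}$. The best constant $K$ in the Gagliardo--Nirenberg inequality
\begin{align}\label{1.4}
\int_{\Hn}|u|^q\md\xi\leq K\left(\int_{\Hn}|\nabla_Hu|^p\md\xi\right)^{\alpha_1}\left(\int_{\Hn}|u|^l\md\xi\right)^{\alpha_2},
\end{align}
for compactly supported Lipschitz $u$, equals the best constant for cylindrical $u$.
\end{corollary}

The case $p=q=2$, $l=1$ is Nash's inequality. The case $q=p$, $l=0$ is the Faber--Krahn inequality. It says that, if $\lambda_p(\Omega)$ is the first Dirichlet eigenvalue of the horizontal $p$-Laplacian, then the infimum of $|\Omega|^{p/Q}\lambda_p(\Omega)$ over bounded open sets is unchanged when only cylindrically symmetric sets are admitted.

Finally, for the sublaplacian $\mathcal L$ we obtain the symmetry of every ground state of $\mathcal Lu+u=u^{q-1}$.

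\begin{theorem}\label{th1.2}
Let $n\geq5$ and $2<q<\frac{2Q}{Q-2}$. Every real minimizer of
\begin{align}\label{1.5}
\frac{\int_{\Hn}(|\nabla_Hu|^2+u^2)\md\xi}{\left(\int_{\Hn}|u|^q\md\xi\right)^{2/q}}
\end{align}
is cylindrical after a left translation.
\end{theorem}

\begin{remark}
The results have the following limits. We do not treat $n\leq4$, $p>\frac{n+1}3$, or H-type groups whose center has dimension greater than one. We do not evaluate \eqref{1.3} in closed form. For $p\neq2$ we prove that some extremal of \eqref{1.1} is cylindrical, but not that all of them are.
\end{remark}

The derivatives of a solution along the rotations in $U(n)$ solve the linearized equation, and they form a Hermitian matrix $M$. We test the second variation with the top eigenvector of $M$, multiplied by a function of the eigenvalues. The symmetry of the Hessian forces this eigenvector to turn in $2n-4$ real directions. This gain outweighs the loss caused by fixing its phase. The axis of rotation is then chosen so that the test functions are admissible.

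Several ingredients are borrowed. Centering a minimizer and summing its second variation over a family of test functions goes back to Hersch \cite{he}. We take it from \cite{fl,qy,wy}, and Kalaj \cite{ka} has used a version of it for isoperimetric sets in rank one symmetric spaces. Working with a compact approximating problem is suggested by \cite{hw}, and a Riemannian approximation is used in \cite{ckl1}. Testing with the length of a vector of Jacobi fields is the idea of Sternberg and Zumbrun \cite{sz}; see \cite{fv} for the Heisenberg group. The new element is the eigenvector test function, together with the pointwise inequality of Lemma \ref{lm3.2}.

Section 2 fixes notation and diagonalizes $M$. In Section 3 we prove that smooth solutions with at most one unstable direction are cylindrical. Section 4 contains the proof of Theorem \ref{th1.1}, and Section 5 those of the corollaries and of Theorem \ref{th1.2}.

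\section{Notations and preliminaries}

Integrals without a domain are over $\Hn$, with respect to Lebesgue measure. Elements of $\C^n$ are column vectors and $^*$ is the conjugate transpose, so that $\langle a,b\rangle=\operatorname{Re}(a^*b)$. We write $t_\pm=\max(\pm t,0)$.

\subsection{Vector fields and symmetries}
For $\beta\in\C^n$, let
\begin{align*}
X_\beta=\partial_\beta+\tfrac12\langle iz,\beta\rangle\partial_w
\end{align*}
be the corresponding left-invariant horizontal field. For $\ep\geq0$ and $x=(\beta,\beta_0)\in\C^n\times\R$, put
\begin{align*}
\nabla_\ep=(\nabla_H,\ep\partial_w),\qquad D_x=X_\beta+\ep\beta_0\partial_w=\langle x,\nabla_\ep\rangle .
\end{align*}
Let $-\operatorname{div}_\ep$ be the formal adjoint of $\nabla_\ep$, so that $\mathcal L=-\operatorname{div}_0\nabla_0$. For $\ep>0$, $\nabla_\ep$ is the gradient of a left-invariant Riemannian metric. We denote by $\mathcal H$ the space of real $\psi\in L^2$ with $\nabla_\ep\psi\in L^2$. The functions in $C_0^\infty$ are dense in $\mathcal H$.

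Left translations and the rotations $(z,w)\mapsto(Uz,w)$, $U\in U(n)$, preserve Lebesgue measure and $|\nabla_\ep v|$.

\subsection{The matrix of angular derivatives}
Let $v$ be a smooth real function. Set
\begin{align}\label{2.1}
\eta=\nabla_zv=\nabla_Hv-\tfrac12(\partial_wv)\,iz,\qquad M=i(z\eta^*-\eta z^*).
\end{align}
The matrix $M$ is Hermitian. For every constant Hermitian matrix $H$,
\begin{align}\label{2.2}
\tr(MH)=2\langle\eta,iHz\rangle=2\frac{\md}{\md t}\Big|_{t=0}v(e^{itH}z,w).
\end{align}
For $z\neq0$, put
\begin{align*}
r=|z|,\quad\omega=\frac zr,\quad y=r\big(\eta-\langle\eta,\omega\rangle\omega\big),\quad R=|y|,\quad\theta=\langle iz,\eta\rangle .
\end{align*}
Then $v$ is cylindrical if and only if $R\equiv0$. We have
\begin{align*}
M=i(\omega y^*-y\omega^*),\qquad\omega^*y=i\theta,\qquad|\theta|\leq R,\qquad\tr M=2\theta .
\end{align*}
The vectors $E_\pm=R\omega\mp iy$ satisfy
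\begin{align*}
E_+^*E_-=0,\qquad|E_\pm|^2=2R(R\pm\theta),\qquad E_+E_+^*-E_-E_-^*=2RM .
\end{align*}
At a point where $\mu:=R+\theta>0$, let $e=E_+/|E_+|$ and $f=E_-/|E_-|$. If $E_-=0$, take for $f$ any unit vector with $e^*f=0$. We will never differentiate $f$. With
\begin{align*}
c=\sqrt{\frac{R+\theta}{2R}},\qquad s=\sqrt{\frac{R-\theta}{2R}},
\end{align*}
we get
\begin{align}\label{2.3}
\omega=ce+sf,\qquad M=2R(c^2ee^*-s^2ff^*),\qquad\mu=2Rc^2,\qquad Me=\mu e .
\end{align}
Let $W$ be the complex orthogonal complement of $e$ and $f$. It has real dimension $2n-4$. It is orthogonal over $\C$ to $z$ and $\eta$, and hence to $\nabla_Hv$.

\subsection{The test functions}
Define
\begin{align}\label{2.4}
N=\Big(R+\frac98\theta\Big)_+,\qquad\phi=Ne,\qquad P=N\Big(ee^*+\frac1{16}I\Big),
\end{align}
with $N=0$ on $\{z=0\}$, and with $\phi=0$, $P=0$ wherever $N=0$. On the open set $\Omega=\{N>0\}$ we have $|E_+|^2>\frac29R^2$, so $\mu$, $e$, $\phi$ and $P$ are smooth there. Everywhere,
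\begin{align}\label{2.5}
|\phi|^2=N^2=\tr(MP).
\end{align}
Each of $\phi$ and $P$ is $R$ times a Lipschitz function of $(\omega,y/R)$. They are therefore locally Lipschitz on $\Hn$, and
\begin{align}\label{2.6}
|\phi|+|P|\leq Cr|\eta|,\qquad|\nabla_\ep\phi|+|\nabla_\ep P|\leq C\big(|\eta|+r|\nabla_\ep\eta|\big).
\end{align}
Their gradients vanish almost everywhere outside $\Omega$.

\section{Second variation and cylindrical symmetry}

Let $\ep\geq0$, and let $v$ be a smooth real solution of
\begin{align}\label{3.1}
-\operatorname{div}_\ep\big(\sigma(|\nabla_\ep v|^2)\nabla_\ep v\big)+h(v)=0\quad\text{on }\Hn .
\end{align}
Here $\sigma$ is smooth and positive on $[0,\infty)$, and $h$ is smooth on an open interval containing the range of $v$. Put $\vartheta(t)=2t\sigma'(t)/\sigma(t)$. Below, $\sigma$ and $\vartheta$ are evaluated at $|\nabla_\ep v|^2$, and $\nu=\nabla_\ep v/|\nabla_\ep v|$. Where $\nabla_\ep v=0$ we have $\vartheta=0$, and $\nu$ plays no role. The quadratic form of the linearized equation is
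\begin{align*}
\mathcal Q(\psi)=\int\Big[\sigma\big(|\nabla_\ep\psi|^2+\vartheta\,(D_\nu\psi)^2\big)+h'(v)\psi^2\Big].
\end{align*}

\begin{proposition}\label{pr3.1}
Let $n\geq5$, and assume the following.
\begin{enumerate}
\item[(H1)] $-1<\vartheta\leq\frac{n-5}3$.
\item[(H2)] $\nabla_\ep v$ and $h'(v)$ are bounded. Moreover $(1+|z|)^2Yv\in L^2$ whenever $Y$ is a product of one or two of the fields $X_\beta$, $\partial_w$.
\item[(H3)] There is a nonnegative $g\in L^2$ with $\int g\,(\partial_wv)_->0$, such that $\mathcal Q(\psi)\geq0$ for all $\psi\in\mathcal H$ with $\int g\psi=0$.
\end{enumerate}
Then $v$ is cylindrical after a left translation.
\end{proposition}

By (H2), the form $\mathcal Q$ is bounded on $\mathcal H$. By \eqref{2.1} and \eqref{2.6}, the real components of $M$, $\phi$ and $P$ belong to $\mathcal H$. The hypotheses are preserved when $v$ and $g$ are translated together. We first use this freedom to obtain a moment zero condition.

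\begin{lemma}\label{lm3.1}
After a left translation of $v$ and $g$, we have $\int g\,\phi=0$ in $\C^n$.
\end{lemma}

\begin{proof}
Write $\phi=\Phi(z,\eta)$. The map $\Phi$ is continuous and $|\Phi(z,\eta)|\leq C|z||\eta|$. Replace $v$ and $g$ by $v((a,0)\circ\cdot)$ and $g((a,0)\circ\cdot)$, where $a\in\C^n$. Since $\nabla_H$ and $\partial_w$ are left-invariant, $\int g\phi$ becomes
\begin{align*}
Z(a)=\int g\;\Phi\Big(z-a,\ \nabla_Hv-\tfrac12(\partial_wv)\,i(z-a)\Big).
\end{align*}
The integrand is bounded by $C(1+|a|)^2g\,(1+|z|)^2(|\nabla_Hv|+|\partial_wv|)$, which is integrable by (H2). So $Z$ is continuous.

Let $|a|\to\infty$ with $a/|a|\to\hat a$. At each fixed point, the vectors $\omega$ and $y$ that enter the integrand satisfy
\begin{align*}
\omega\to-\hat a,\qquad\frac{y}{|a|^2}\to-\tfrac12(\partial_wv)\,i(-\hat a).
\end{align*}
The function $\phi$ is continuous in $(\omega,y)$ and positively homogeneous of degree one in $y$. For $y=t\,i\omega$ it equals $\frac{17}8t_+\,\omega$. By dominated convergence,
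\begin{align*}
\frac{Z(a)}{|a|^2}\to-\frac{17}{16}\,\hat a\int g\,(\partial_wv)_- .
\end{align*}
Hence $\langle Z(a),a\rangle<0$ on a large sphere, and $Z$ has a zero by Brouwer's theorem.
\end{proof}

For a quadratic form $T$ on $\C^n\times\R$, define at each point of $\Hn$
\begin{align*}
\Tr T=\sum_jT(x_j)+\vartheta\,T(\nu),
\end{align*}
where $\{x_j\}$ is a real orthonormal basis. Since $\vartheta>-1$, we have $\Tr T>0$ whenever $T\geq0$ and $T\neq0$. On $\Omega$, consider
\begin{align*}
\mathcal T(x)=|D_x\phi|^2-\tr(D_xM\,D_xP).
\end{align*}
The next lemma is the main step. It does not use the equation.

\begin{lemma}\label{lm3.2}
Let $n\geq5$ and assume \emph{(H1)}. Then $\Tr\mathcal T\leq0$ on $\Omega$. If $\Tr\mathcal T$ vanishes identically on $\Omega$, then $\Omega$ is empty.
\end{lemma}

\begin{proof}
Fix a point of $\Omega$ and a vector $x=(\beta,\beta_0)$, and write $D=D_x$. Since $|e|=1$,
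\begin{align*}
De=i\gamma e+\zeta f+\Xi,\qquad\gamma\in\R,\quad\zeta=\zeta_1+i\zeta_2\in\C,\quad\Xi\in W,
\end{align*}
where $\gamma,\zeta,\Xi$ are real-linear in $x$.

\emph{Step 1: a formula for $\mathcal T$.} Differentiating $Me=\mu e$ and using \eqref{2.3}, we obtain
\begin{align}\label{3.2}
(DM)e=(D\mu)e+(\mu-M)De=(D\mu)e+2R\zeta f+\mu\Xi .
\end{align}
On $\Omega$ we have $N=\mu+\frac18\theta=\mu+\frac1{16}\tr M$. Therefore
\begin{align*}
\tr(DM\,DP)&=DN\Big(e^*(DM)e+\frac1{16}\tr DM\Big)+2N\langle De,(DM)e\rangle\\
&=(DN)^2+2N\big(2R|\zeta|^2+\mu|\Xi|^2\big),\\
|D\phi|^2&=(DN)^2+N^2\big(\gamma^2+|\zeta|^2+|\Xi|^2\big).
\end{align*}
Put $\kappa=N/\mu$, so that $N=2Rc^2\kappa$ and $0<\kappa\leq\frac{17}{16}$. Subtracting gives
\begin{align}\label{3.3}
\frac{\mathcal T(x)}{2RN}=\kappa c^2\gamma^2-(2-\kappa c^2)|\zeta|^2-(2-\kappa)c^2|\Xi|^2 .
\end{align}

\emph{Step 2: the phase of $e$.} Differentiating $\omega^*e=c$ gives $(D\omega)^*e+ic\gamma+s\zeta=Dc$. Here $D\omega=(\beta-\langle\beta,\omega\rangle\omega)/r$ and $\langle\omega,ie\rangle=0$. Taking imaginary and real parts,
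\begin{align}\label{3.4}
c\gamma=b-s\zeta_2,\quad\text{where }b=\frac{\langle\beta,ie\rangle}r,\qquad\quad Dc=\langle D\omega,e\rangle+s\zeta_1 .
\end{align}
Since $c^2+s^2=1$,
\begin{align*}
\kappa(b-s\zeta_2)^2-(2-\kappa c^2)\zeta_2^2=\kappa b^2-2\kappa sb\zeta_2-(2-\kappa)\zeta_2^2\leq\frac{\kappa(2-\kappa c^2)}{2-\kappa}\,b^2 .
\end{align*}
Let $\tau=\theta/R\in(-\frac89,1]$ and $d=\kappa-1=\frac{\tau}{8(1+\tau)}$. Then $\kappa c^2=\frac12+\frac9{16}\tau$, and a direct calculation gives
\begin{align*}
\Lambda:=\frac32(2-\kappa)^2-\kappa(2-\kappa c^2)=\frac{81}{16}\tau d+\frac32d^2 .
\end{align*}
Thus $\Lambda\geq0$, with equality only if $\theta=0$. From \eqref{3.3} we now get
\begin{align}\label{3.5}
\frac{\mathcal T(x)}{2RN}\leq(2-\kappa)\Big(\frac32b^2-c^2|\Xi|^2\Big)-\frac{\Lambda\,b^2}{2-\kappa}-(2-\kappa c^2)\zeta_1^2 .
\end{align}

\emph{Step 3: the symmetry of the Hessian.} Let $x=(\beta,0)$ with $\beta\in W$. Then $\langle iz,\beta\rangle=0$, so $D=\partial_\beta$ at our point, and
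\begin{align*}
DM=i\big(\beta\eta^*+z(\partial_\beta\eta)^*-(\partial_\beta\eta)z^*-\eta\beta^*\big).
\end{align*}
The orthogonal projection $\Pi$ onto $W$ annihilates $z$ and $\eta$, and $z^*e=rc$. So \eqref{3.2} yields
\begin{align*}
\mu\,\Xi=\Pi(DM)e=i\big((\eta^*e)\beta-rc\,\Pi\,\partial_\beta\eta\big).
\end{align*}
By \eqref{2.1}, $\mu=e^*Me=-2rc\operatorname{Im}(\eta^*e)$. Hence
\begin{align*}
-i\mu\,\Xi=\Big[\operatorname{Re}(\eta^*e)\beta-rc\,\Pi\,(\nabla_z^2v)\beta\Big]-\frac{\mu}{2rc}\,i\beta .
\end{align*}
As real-linear maps of $\beta\in W$, the bracket is symmetric and the last term is skew-symmetric. They are orthogonal for the Hilbert--Schmidt product. Summing over a real orthonormal basis of $W$, we obtain
\begin{align}\label{3.6}
c^2\sum|\Xi|^2\geq\frac{2n-4}{4r^2}.
\end{align}

\emph{Step 4: the trace.} The vector $\nu$ is orthogonal to $W\times\{0\}$. Compute $\Tr$ in an orthonormal basis that contains $\nu$ and a basis of $W\times\{0\}$. By \eqref{3.6} and (H1),
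\begin{align*}
\Tr\big(c^2|\Xi|^2\big)\geq\frac{n-2}{2r^2},\qquad
\Tr\Big(\frac32b^2\Big)\leq\frac{3(1+\vartheta_+)}{2r^2}\leq\frac{n-2}{2r^2}.
\end{align*}
Together with \eqref{3.5}, this proves $\Tr\mathcal T\leq0$.

Suppose that $\Tr\mathcal T=0$ throughout $\Omega$. Since $\Tr(b^2)>0$, \eqref{3.5} shows that $\Lambda=0$ and that $\zeta_1=0$ for every $x$. So $\theta=0$ and $c^2=\frac12$ on the open set $\Omega$. The second identity in \eqref{3.4} then gives $\langle D\omega,e\rangle=0$ for every $x$. But for $x=(e,0)$ this quantity equals $(1-c^2)/r\neq0$. Hence $\Omega$ is empty.
\end{proof}

\textbf{Proof of Proposition \ref{pr3.1}.} Translate $v$ and $g$ as in Lemma \ref{lm3.1}. For each Hermitian $H$, the functions $v(e^{itH}z,w)$ solve \eqref{3.1}. Differentiating at $t=0$ and using \eqref{2.2}, we see that each component of $M$ solves the linearized equation. We test it with the corresponding component of $P\in\mathcal H$ and add. By \eqref{2.5},
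\begin{align*}
\int\Big[\sigma\Tr\big(x\mapsto\tr(D_xM\,D_xP)\big)+h'(v)N^2\Big]=0 .
\end{align*}
Let $\phi_1,\dots,\phi_{2n}$ be the real components of $\phi$. Each is orthogonal to $g$. So (H3), \eqref{2.5} and the last identity give
\begin{align*}
0\leq\sum_{j=1}^{2n}\mathcal Q(\phi_j)=\int\Big[\sigma\Tr\big(x\mapsto|D_x\phi|^2\big)+h'(v)N^2\Big]=\int_\Omega\sigma\Tr\mathcal T .
\end{align*}
The last integrand is continuous on $\Omega$, and it is nonpositive by Lemma \ref{lm3.2}. It therefore vanishes identically, and the same lemma shows that $\Omega$ is empty.

This means that $\theta\leq-\frac89R\leq0$ for $z\neq0$. But $\theta$ is the derivative of $v$ along the circles $t\mapsto(e^{it}z,w)$, so it has mean zero on each of them. Hence $\theta\equiv0$, and then $R\equiv0$. \qed

\section{Proof of Theorem \ref{th1.1}}

Suppose that some $u\in\Lip_c^+$ violates \eqref{1.2}. That is,
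\begin{align*}
E:=\int|\nabla_Hu|^p+\int A(u)<\Psi(m_*),\qquad m_*:=\int B(u)>0 .
\end{align*}
We will find a cylindrical function that violates \eqref{1.2} as well. It will be a truncation of the minimizer of a smooth problem.

We first regularize the data. The hypotheses on $\Psi$ give
\begin{align*}
\Psi(t)\geq\Psi(m_*)\min\Big\{\frac t{m_*},1\Big\}\geq\Psi_0(t):=\frac{\Psi(m_*)\,t}{(m_*^k+t^k)^{1/k}} .
\end{align*}
Fix an integer $k$ so large that $E<\Psi_0(m_*)$. The function $\Psi_0$ is smooth, increasing and bounded, and $\Psi_0(t)/t$ is bounded and strictly decreasing.

Extend $A$ and $B$ by zero to negative arguments, and put $L=\max u$. Let $\chi_0\geq0$ be smooth, with integral one and support in $[\frac12,1]$. For $\ep,\delta\in(0,1)$, define
\begin{align*}
A_0(t)&=\ep t^2+\int_\R\big(A+\ep\mathbf 1_{(0,\infty)}\big)(|t|-\delta\lambda)\,\chi_0(\lambda)\md\lambda,\\
B_0(t)&=\int_\R\min\big\{B(|t|-2\delta\lambda),B(L)\big\}\,\chi_0(\lambda)\md\lambda,\\
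F(t)&=(\ep^2+t^2)^{p/2}-\ep^p+\ep t^2 .
\end{align*}
These functions are smooth, even and nondecreasing in $|t|$, and $F$ is convex. We have $A_0(t)=\ep t^2$ for $|t|\leq\delta/2$. The function $B_0$ vanishes for $|t|\leq\delta$ and is constant for $|t|\geq L+2\delta$. Moreover,
\begin{align}\label{4.1}
F(t)\geq|t|^p-\ep\ \ (t\in\R),\qquad A_0(t)\geq A(t-\delta)+\ep,\quad B_0(t)\leq B(t-\delta)\ \ (t>\delta).
\end{align}
With $\bar p=\max(p,2)$, the function $F(t)$ is comparable to $t^2+|t|^{\bar p}$, and $|F'(t)|\leq C(|t|+|t|^{\bar p-1})$.

Let $\mathcal X$ be the set of bounded $v\in\mathcal H$ with $\nabla_\ep v\in L^{\bar p}$. Put
\begin{align*}
\mathcal E(v)=\int\big[F(|\nabla_\ep v|)+A_0(v)\big],\qquad m(v)=\int B_0(v),\qquad
S=\inf_{v\in\mathcal X,\ m(v)>0}\frac{\mathcal E(v)}{\Psi_0(m(v))} .
\end{align*}
As $\delta\to0$ we have $m(u)\to m_*$. For fixed $\delta$ we have $\limsup_{\ep\to0}\mathcal E(u)\leq E$, because $A_0(t)\leq A(t)+\ep+\ep t^2$ for $t\geq0$. We may therefore fix $\delta$ and then $\ep$ so that
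\begin{align}\label{4.2}
S<1 .
\end{align}
From now on, constants may depend on $k$, $\delta$ and $\ep$.

\begin{lemma}\label{lm4.1}
The infimum $S$ is positive, and it is attained by a nonnegative $v\in\mathcal X$.
\end{lemma}

\begin{proof}
We use the concentration-compactness argument of Lions \cite{li}. Let $v_j$ be a minimizing sequence with $\mathcal E(v_j)\leq\Psi_0(m_j)$, where $m_j=m(v_j)$. Replacing $v_j$ by $\min\{|v_j|,L+2\delta\}$, we may assume $0\leq v_j\leq L+2\delta$. Since $\Psi_0$ is bounded, so is $\mathcal E(v_j)$. Also
\begin{align}\label{4.3}
\|v_j\|_{\mathcal H}^2\leq C\mathcal E(v_j)\leq Cm_j,\qquad m_j\leq C\|v_j\|_2^2 .
\end{align}

Cover $\Hn$, with bounded overlap, by left translates $O_i$ of a Euclidean ball. Let $q_0>2$ be the Sobolev exponent in dimension $2n+1$. Since $B_0(t)\leq C|t|^{q_0}$, the Sobolev inequality on $O_i$ gives
\begin{align*}
\Big(\int_{O_i}B_0(v_j)\Big)^{2/q_0}\leq C\int_{O_i}\big(|\nabla_\ep v_j|^2+v_j^2\big).
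\end{align*}
Summing over $i$,
\begin{align*}
m_j\leq C\|v_j\|_{\mathcal H}^2\,\sup_i\Big(\int_{O_i}B_0(v_j)\Big)^{1-2/q_0}.
\end{align*}
By \eqref{4.3}, the supremum is bounded below. After left translations and passing to a subsequence, $v_j$ converges weakly in $\mathcal H$ and almost everywhere to some $v\in\mathcal X$, and $m_j\to m_\infty$ with $0<m(v)\leq m_\infty<\infty$. It also follows from \eqref{4.3} that $S>0$.

Let $\mathcal B_\ell$ be the Riemannian ball of radius $\ell\geq1$ about the origin. Take a Lipschitz function $0\leq\chi\leq1$ that vanishes on $\mathcal B_\ell$, equals one outside $\mathcal B_{2\ell}$, and satisfies $|\nabla_\ep\chi|\leq1/\ell$. We have $|\nabla_\ep(\chi v_j)|\leq|\nabla_\ep v_j|+v_j/\ell$ and $A_0(\chi v_j)\leq A_0(v_j)$. The bound on $F'$ and H\"older's inequality give
\begin{align*}
S\Psi_0(m(\chi v_j))\leq\mathcal E(\chi v_j)\leq\int_{\Hn\setminus\mathcal B_\ell}\big[F(|\nabla_\ep v_j|)+A_0(v_j)\big]+\frac C\ell .
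\end{align*}
Furthermore,
\begin{align*}
\liminf_jm(\chi v_j)\geq m_\infty-\int_{\mathcal B_{2\ell}}B_0(v)\geq m_\infty-m(v).
\end{align*}
We let $j\to\infty$, using lower semicontinuity on $\mathcal B_\ell$, and then let $\ell\to\infty$. This yields
\begin{align*}
S\Psi_0(m_\infty)\geq\mathcal E(v)+S\Psi_0(m_\infty-m(v))\geq S\Psi_0(m(v))+S\Psi_0(m_\infty-m(v)).
\end{align*}
Since $\Psi_0(t)/t$ is strictly decreasing, we must have $m(v)=m_\infty$. Then $v$ is a minimizer.
\end{proof}

\begin{lemma}\label{lm4.2}
The minimizer $v$ is smooth, tends to zero at infinity, and satisfies the hypotheses of Proposition \ref{pr3.1}.
\end{lemma}

\begin{proof}
The function $v$ minimizes $\mathcal E-S\Psi_0\circ m$ on $\mathcal X$. It is therefore a weak solution of \eqref{3.1} with
\begin{align*}
\sigma(t)=p(\ep^2+t)^{p/2-1}+2\ep,\qquad h=A_0'-S\Psi_0'(m(v))B_0' .
\end{align*}
Here $\vartheta$ lies between $0$ and $p-2$, and it never equals $-1$. Since $p-2\leq\frac{n-5}3$ and $n\geq5$, (H1) holds.

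In coordinates on a fixed ball, \eqref{3.1} is an equation in divergence form with smooth data. Its ellipticity matrix is comparable to $(1+|\nabla v|)^{\bar p-2}I$. Bounded weak solutions of such equations are smooth, with interior bounds on all derivatives that depend only on the data and on $\sup|v|$ \cite[Chapter 4]{lu}. By left invariance, all left-invariant derivatives of $v$ are bounded on $\Hn$. Since $v\in L^2$, it tends to zero at infinity.

We may now regard \eqref{3.1} as the linear, uniformly elliptic equation
\begin{align*}
-\operatorname{div}_\ep(\sigma\nabla_\ep v)+Vv=0,\qquad V=h(v)/v .
\end{align*}
Its coefficients have bounded left-invariant derivatives, and $V=2\ep$ outside a compact set. Testing with $\varphi^2v$, where $\varphi=\exp(\lambda\min\{|z|,j\})$, gives
\begin{align}\label{4.4}
\int V\varphi^2v^2\leq\int\sigma|\nabla_\ep\varphi|^2v^2\leq\lambda^2(\sup\sigma)\int\varphi^2v^2 .
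\end{align}
Choose $\lambda>0$ with $\lambda^2\sup\sigma\leq\ep$ and let $j\to\infty$. We get $e^{\lambda|z|}v\in L^2$. The interior $L^2$ estimates for the linear equation are uniform over unit balls, so the same holds for every left-invariant derivative of $v$. This proves (H2).

Finally, let $g=B_0'(v)$, which is nonnegative and compactly supported. The function $B_0(v)$ has compact support and is not identically zero, so
\begin{align*}
\int g\,(\partial_wv)_-=\int\big(\partial_wB_0(v)\big)_->0 .
\end{align*}
The second variation of $\mathcal E-S\Psi_0\circ m$ at $v$ gives
\begin{align*}
\mathcal Q(\psi)\geq S\Psi_0''(m(v))\Big(\int g\psi\Big)^2
\end{align*}
for $\psi\in C_0^\infty$, and by density for all $\psi\in\mathcal H$. This proves (H3).
\end{proof}

\textbf{Proof of Theorem \ref{th1.1}.} By Lemma \ref{lm4.2} and Proposition \ref{pr3.1}, we may assume that $v$ is cylindrical. Then $\tilde v=(v-\delta)_+$ is a cylindrical element of $\Lip_c^+$. By \eqref{4.1} and \eqref{4.2},
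\begin{align*}
\int|\nabla_H\tilde v|^p+\int A(\tilde v)
&\leq\int_{\{v>\delta\}}\big[F(|\nabla_\ep v|)+A_0(v)\big]\\
&\leq\mathcal E(v)=S\Psi_0(m(v))<\Psi_0(m(v))\leq\Psi\Big(\int B(\tilde v)\Big).
\end{align*}
So $\tilde v$ violates \eqref{1.2}, which completes the proof. \qed

\section{Proofs of Corollaries \ref{co1.1} and \ref{co1.2} and of Theorem \ref{th1.2}}

In both corollaries we may restrict to $u\in\Lip_c^+$, by passing from $u$ to $|u|$.

\medskip
\textbf{Proof of Corollary \ref{co1.1}.} Let $S'\geq S_{n,p}$ be the best constant in \eqref{1.1} for cylindrical $u\in\Lip_c^+$. Theorem \ref{th1.1}, with $A=0$, $B(t)=t^{p^*}$ and $\Psi(t)=S't^{p/p^*}$, shows that $S_{n,p}=S'$. For $u=U(\varrho,w)$ with $\varrho=|z|^2/4$, we have $|\nabla_Hu|^2=\varrho|\nabla U|^2$. On radial functions, $\mathrm dz$ becomes $\frac{(4\pi)^n}{\Gamma(n)}\varrho^{n-1}\,\mathrm d\varrho$. This gives \eqref{1.3}.

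Now let $p>1$, and take a cylindrical minimizing sequence with $\|u_j\|_{p^*}=1$. Vassilev \cite{va} proved that every minimizing sequence for \eqref{1.1} has a subsequence that converges in $L^{p^*}$ to an extremal $u$, after suitable dilations and left translations. After these transformations, each $u_j$ is invariant under the rotations about some axis $\{z=a_j\}$.

The rotation by the angle $\pi$ about this axis preserves measure and sends $z$ to $2a_j-z$. Choose a compact set that carries more than half of $\int u^{p^*}$. If $|a_j|\to\infty$ along a subsequence, this rotation eventually maps the set to a disjoint one, which contradicts $\|u_j\|_{p^*}=1$. So we may assume $a_j\to a$. Then $u$ is invariant under the rotations about $\{z=a\}$, and a left translate of $u$ is cylindrical. \qed

\medskip
\textbf{Proof of Corollary \ref{co1.2}.} Write $I_1=\int|\nabla_Hu|^p$, $I_2=\int u^l$ and $I_3=\int u^q$. Put $\alpha=\alpha_1+\alpha_2$, and note that $\alpha>1$. Let $K'$ be the best constant in \eqref{1.4} for cylindrical functions. It is finite by \eqref{1.1} and H\"older's inequality. With $C_0=\alpha_1^{\alpha_1}\alpha_2^{\alpha_2}\alpha^{-\alpha}$, we have
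\begin{align*}
I_1^{\alpha_1}I_2^{\alpha_2}\leq C_0(I_1+I_2)^\alpha ,
\end{align*}
with equality when $I_1/I_2=\alpha_1/\alpha_2$. Hence every cylindrical $u$ satisfies
\begin{align}\label{5.1}
I_1+I_2\geq\Big(\frac{I_3}{C_0K'}\Big)^{1/\alpha}.
\end{align}
Apply Theorem \ref{th1.1} with $A(t)=t^l\,\mathbf 1_{\{t>0\}}$ and $B(t)=t^q$. It shows that \eqref{5.1} holds for all $u\in\Lip_c^+$.

Inequality \eqref{1.4} is invariant under the dilations $(z,w)\mapsto(\lambda z,\lambda^2w)$, and any $u\neq0$ can be dilated so that $I_1/I_2=\alpha_1/\alpha_2$. For such $u$, \eqref{5.1} is exactly \eqref{1.4} with constant $K'$. Thus $K=K'$. \qed

\medskip
\textbf{Proof of Theorem \ref{th1.2}.} Let $u$ minimize \eqref{1.5}. After multiplication by a positive constant, both $u$ and $|u|$ are finite energy weak solutions of
\begin{align*}
\mathcal Lu+u=|u|^{q-2}u .
\end{align*}
We use the standard local boundedness and Harnack estimates for $\mathcal L$ \cite{cdg}. They show that $u$ is continuous and bounded, that it tends to zero at infinity, and that $|u|>0$. So we may assume $u>0$.

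They also show that $u/u(\xi)$ lies between two fixed positive constants on a ball of fixed radius about any point $\xi$. Folland's interior estimates \cite{fo}, applied to $u/u(\xi)$, imply that $u$ is smooth and that $|Yu|\leq C_Yu$ for every left-invariant differential operator $Y$. The argument of \eqref{4.4}, with $\sigma=1$ and $V=1-u^{q-2}$, gives $e^{\lambda|z|}u\in L^2$ for some $\lambda>0$.

Thus $u$ solves \eqref{3.1} with $\ep=0$, $\sigma=1$ and $h(t)=t-t^{q-1}$, and (H1) and (H2) hold. Minimality gives $\mathcal Q(\psi)\geq0$ whenever $\int u^{q-1}\psi=0$. The function $g=u^{q-1}$ is positive and belongs to $L^2$. Also $(\partial_wu)_-\not\equiv0$, because $u$ is positive and tends to zero at infinity. So (H3) holds, and the theorem follows from Proposition \ref{pr3.1}. \qed

\end{document}
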